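\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\gen}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\newtheoremstyle{cplain}{}{}{\itshape}{}{\bfseries}{.}{ }
 {(\thmnumber{#2})\:\thmname{#1}}
\newtheoremstyle{cdef}{}{}{}{}{\bfseries}{.}{ }
 {(\thmnumber{#2})\:\thmname{#1}}
\theoremstyle{cplain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thmA}[lemma]{Theorem A}
\newtheorem{thmB}[lemma]{Theorem B}
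\newtheorem{thmC}[lemma]{Theorem C}
\theoremstyle{cdef}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rems}[lemma]{Remarks}
\theoremstyle{remark}
\newtheorem*{exms}{Examples}
\newtheorem*{urem}{Remark}

\begin{document}

\title[On the Flat Tori which Immerse in the 3-Sphere]
{On the Flat Tori which Admit\\ an Isometric Immersion into the 3-Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T=\R^2/\Lambda$ be a flat torus. In 1988, Y.~Kitagawa showed that every
flat torus in the unit sphere $\Ss^3$ is built from two closed curves on
$\Ss^2$, but this does not tell which lattices $\Lambda$ occur. We give a
necessary and sufficient condition on $\Lambda$ for $T$ to admit a smooth
isometric immersion into $\Ss^3$. Among the tori of diameter at most $\pi$,
only the Clifford tori do. A torus of larger diameter does unless it lies in
one of a sequence of explicit regions $G_3,G_5,G_7,\dots$ of thin tori. No
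torus in $G_j$ is immersible for $j\geq5$, and in $G_3$ the question is decided
by testing finitely many pairs of vectors. In particular, a square torus is
immersible if and only if its side is at least $\pi\sqrt2$, and every flat
torus of area at least $4\pi^2$ is immersible. The main step is to find all the
values taken by the pair (length, total geodesic curvature) on closed spherical
curves with geodesic curvature in a given interval.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection*{History of the problem}
The simplest flat surfaces in the unit sphere $\Ss^3\subset\R^4$ are the
\emph{Clifford tori}, the products of two circles of radii $r_1,r_2$ with
$r_1^2+r_2^2=1$. Intrinsically, these are the rectangular tori of diameter
$\pi$. L.~Bianchi \cite{Bia} showed that any flat surface in $\Ss^3$ is locally
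the quaternionic product of two of its asymptotic curves (see also \cite{Spi}),
and S.-T.~Yau \cite{Yau} asked for a classification of the closed ones.

In 1985, U.~Pinkall \cite{Pin} computed the lattice of the preimage of a closed
curve under the Hopf map, and deduced that every flat torus is realized in
$\Ss^3$ after a suitable rescaling. Y.~Kitagawa \cite{Kit1} then proved that
the asymptotic curves of a flat torus in $\Ss^3$ are closed, so that all such
tori arise from pairs of closed curves on $\Ss^2$ whose geodesic curvatures
have disjoint ranges. Another description, in terms of the Gauss map, is due to
J.~Weiner \cite{Wei1}.

These results parametrize the immersions, but they leave open the intrinsic
side of the problem: \emph{Given a flat torus, does it admit an isometric
immersion into $\Ss^3$?} The lattice of the torus is expressed through the
lengths and total geodesic curvatures of the two curves (cf.~\cite{Kit2}), so
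one has to know which values these can take when the curvature is constrained.
Weiner \cite{Wei2} obtained isoperimetric inequalities for closed curves
without constraints. A.~Borisenko and K.~Drach \cite{BD} obtained a reverse
isoperimetric inequality for convex curves whose curvature is bounded below.

The strongest obstruction that we know of is very recent. K.~Enomoto,
Y.~Kitagawa and M.~Umehara \cite{EKU} proved that every flat torus immersed in
$\Ss^3$ contains antipodal points, which settles a problem going back to
\cite{EKW}. In particular, its intrinsic diameter is at least $\pi$. To our
knowledge, no characterization of the immersible tori has been available, even
among rectangular ones.

\subsection*{Brief overview of this work}
We give such a characterization. For tori which are not too thin, the diameter
is the only obstruction: The torus is immersible if and only if it is a
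Clifford torus or has diameter greater than $\pi$. For thin tori there are
infinitely many further obstructions. Thus, the rectangular torus with sides
$1$ and $2\pi$ is immersible, the one with sides $1$ and $3\pi$ is not, and the
one with sides $1$ and $4\pi$ is immersible again.

More precisely, let $\Lambda$ have the reduced basis $(a,0)$, $(b,h)$. For odd
$j\geq3$, we say that the torus lies in the \emph{gap} $G_j$ if
$a=2\pi\sin\phi$ for some $\phi\in(0,\frac\pi2)$, $h<2j\pi\cos\phi$ and
\begin{equation}\label{E:gap}
 \cos^2\phi\,\cos\Big(\frac{h}{j\cos\phi}\Big)
 +\sin^2\phi\,\cos\Big(\frac{2\pi b}{ja}\Big)\leq-\cos\frac{\pi}{j}.
\end{equation}
Every torus of diameter greater than $\pi$ outside the gaps is immersible. No
torus in $G_j$ with $j\geq5$ is immersible, nor is any rectangular torus in
$G_3$. The rest of $G_3$ does contain immersible tori. There we do not obtain a
single inequality like \eqref{E:gap}; the answer is given by our general
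criterion, applied to finitely many pairs of vectors.

The method comes from the work of N.~Saldanha and P.~Z\"uhlke \cite{SZ}, who
extended a theorem of J.~Little \cite{Lit} by finding the components of the
space of closed curves on $\Ss^2$ with geodesic curvature in an interval. Their
main tool is \emph{grafting}: When an arc is inserted into a curve, the final
lifted frame is multiplied by a conjugate of the final lifted frame of that
arc. They use this to lengthen a closed curve while keeping it closed. We apply
it in reverse, to take a closed curve apart into $j$ pieces with equal lengths
and equal total geodesic curvatures. This gives one inequality for each $j$.
The inequalities are then shown to be sufficient by means of a variant of their
\emph{bending of the $k$-equator}. Surfaces are not considered in \cite{SZ}.

\subsection*{Outline of the sections}
In \S1 a curve is encoded by the logarithmic derivative of its lifted frame,
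and the immersion problem is reduced to a problem about curves. This reduction
is essentially Kitagawa's. The main theorems are stated in \S2, together with
some examples.

The problem about curves is solved in the next two sections. The necessary
conditions are obtained by grafting in \S3, and the curves which realize all
remaining values are constructed in \S4.

We return to tori in \S5, where we treat those which lie in no gap. The gaps
are studied in \S6. The proofs of the main theorems are assembled in \S7, and
two standard facts about perturbations of curves are proved in an appendix.

\section{Curves on the 2-Sphere and Flat Tori in the 3-Sphere}

\subsection*{Basic definitions and notation}
We regard $\Ss^3$ as the group of unit quaternions. Its distance function $d$
is bi-invariant. Hence $\norm{q}=d(1,q)=\arccos(\re q)$ is invariant under
conjugation, and
\begin{equation}\label{E:norm}
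 \norm{qq'}\leq\norm q+\norm{q'},\qquad \norm{-q}=\pi-\norm q,\qquad
 d(q^n,q'^n)\leq n\,d(q,q').
\end{equation}
The Euclidean plane is identified with $\E=\R\bi+\R\bk$, and $x\bi+y\bk$ is
also written $(x,y)$. A flat torus $T=\E/\Lambda$ is \emph{immersible} if it
has an isometric immersion of class $C^\infty$ into $\Ss^3$. Given linearly
independent unit vectors $e,f\in\E$, the \emph{sector} with \emph{edges} $e,f$
is
\[
 S(e,f)=\{xe+yf : x,y>0\}.
\]
Its \emph{angle} $\rho\in(0,\pi)$ is the angle between $e$ and $f$.

\begin{defn}
A \emph{control} is a piecewise continuous map $u\colon[0,t_1]\to\E$. It is a
control \emph{in} a subset of $\E$ if its values and one-sided limits lie in
that subset. Its \emph{frame} $\Phi_u\colon[0,t_1]\to\Ss^3$ is the solution of
$\dot\Phi_u=\Phi_uu$, $\Phi_u(0)=1$. Its \emph{displacement} and
\emph{holonomy} are
\[
 \Delta(u)=\int_0^{t_1}u(t)\,dt\in\E\qquad\text{and}\qquad
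 H(u)=\Phi_u(t_1)\in\Ss^3.
\]
\end{defn}

Both are unchanged by an increasing reparametrization of $\Phi_u$. For a
concatenation we have $\Delta(u*v)=\Delta(u)+\Delta(v)$ and $H(u*v)=H(u)H(v)$.
The \emph{reverse} $t\mapsto-u(t_1-t)$ has displacement $-\Delta(u)$ and
holonomy $H(u)^{-1}$. We write $[W]$ for a constant control with displacement
$W$; its holonomy is $\exp W$. Finally,
$d(H(u),H(v))\leq\int\abs{u-v}$ for controls with the same domain, because
$\Phi_u\Phi_v^{-1}$ has speed $\abs{u-v}$.

\subsection*{Lifted frames}
Let $\gamma$ be a regular curve on $\Ss^2$ with geodesic curvature $\kappa$.
The lift to $\Ss^3$ of its frame (position, tangent, normal) has logarithmic
derivative $u=\frac12\abs{\dot\gamma}(\kappa\bi+\bk)$; see \cite{SZ}, \S3.
Conversely, any $u$ in the upper half-plane comes from the curve
$\gamma=\Phi_u\bi\Phi_u^{-1}$. Therefore
\begin{equation}\label{E:curve}
 2\Delta(u)=\Big(\int_\gamma\kappa\,ds\,,\ \operatorname{length}(\gamma)\Big),
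\end{equation}
and the initial and final frames of $\gamma$ agree if and only if $H(u)=\pm1$.
The condition $\cot\rho_1<\kappa<\cot\rho_2$, with $0<\rho_1-\rho_2<\pi$, says
that $u$ is a control in the sector with edges $(\cos\rho_i,\sin\rho_i)$.
Passing to a parallel curve (a \emph{translation} in \cite{SZ}) rotates $\E$,
so it is natural to allow sectors in any position.

\begin{defn}
Let $S$ be a sector and $\eps=\pm1$. We denote by $R_\eps(S)$ the set of all
$\Delta(u)$, where $u$ is the restriction to a period of a smooth periodic map
$\R\to S$, and $H(u)=\eps$.
\end{defn}

\begin{rems}\label{R:basic}
Let $W\in R_\eps(S)$. Then $W\in S$, $-W\in R_\eps(-S)$, and
$nW\in R_{\eps^n}(S)$ for $n\geq1$. Moreover, $W\in R_\eps(S')$ if
$S'\supset S$, and also if the edges of $S'$ are close enough to those of $S$,
since $u$ has compact image.
\end{rems}

\subsection*{The lattice of a flat torus}

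\begin{defn}
Two vectors $U,V\in\E$, with signs $\eps,\eps'$, form a \emph{compatible pair}
if there are independent unit vectors $e,f$ such that
\[
 U\in R_\eps\big(S(e,f)\big)\qquad\text{and}\qquad
 V\in R_{\eps'}\big(S(e,-f)\big).
\]
We call $e$ the \emph{common edge}. The \emph{sign} of $mU+nV$ ($m,n\in\Z$) is
$\eps^m\eps'^n$, and the lattice of vectors of sign $+1$ is denoted by
$\Lambda(U,V)$.
\end{defn}

By (\ref{R:basic}), exchanging $U$ and $V$, or replacing one of them by its
negative, gives a compatible pair with the same lattice. The next result is
essentially contained in \cite{Kit1} and \cite{Kit2}. We prove it in the form
that we need.

\begin{prop}\label{P:kitagawa}
The torus $\E/\Lambda$ is immersible if and only if
$\Lambda\subset\Lambda(U,V)$ for some compatible pair $(U,V)$.
\end{prop}

\begin{proof}
Let $u,v\colon\R\to\E$ be smooth, of norm $1$, and such that $u(s),v(t)$ are
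independent for all $s,t$. Set
\begin{equation}\label{E:product}
 \Psi(s,t)=\int_0^su-\int_0^tv,\qquad G(s,t)=\Phi_u(s)\Phi_v(t)^{-1}.
\end{equation}
Since $G_s=\Phi_uu\Phi_v^{-1}$ and $G_t=-\Phi_uv\Phi_v^{-1}$, the maps $\Psi$
and $G$ induce the same metric on $\R^2$. The normal $\Phi_u\bj\Phi_v^{-1}$ is
orthogonal to $G_{ss}=\Phi_u(\dot u-1)\Phi_v^{-1}$ and likewise to $G_{tt}$, so
the coordinate curves of $G$ are asymptotic.

Given a compatible pair, take the corresponding periodic controls,
reparametrized to have norm $1$, and let $p,q$ be their periods. Then
\[
 \Psi(s+mp,t-nq)=\Psi(s,t)+mU+nV,\qquad G(s+mp,t-nq)=\eps^m\eps'^nG(s,t).
\]
Thus $\Psi$ covers a local diffeomorphism of tori which is an isomorphism on
fundamental groups, and so $\Psi$ is a diffeomorphism. The isometric immersion
$G\circ\Psi^{-1}$ is invariant under $\Lambda(U,V)$.

Conversely, let $F\colon\E\to\Ss^3$ be a $\Lambda$-invariant isometric
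immersion. Its shape operator has determinant $-1$, so there are two
independent unit asymptotic vector fields on $\E$. It is a classical
consequence of the Codazzi equations that they commute (\cite{Spi}, ch.~7).
They are complete, hence their flows define a covering map
$\Psi\colon\R^2\to\E$ with $\Psi(0,0)=0$, which must be a diffeomorphism. The
vector $\Psi_{st}$ is orthogonal to the unit vectors $\Psi_s$ and $\Psi_t$, so
it vanishes, and $\Psi$ has the form \eqref{E:product}. Now $F\circ\Psi$ and
$G$ have the same metric and the same asymptotic directions. Their second
fundamental forms therefore agree up to sign, and after an isometry of $\Ss^3$
we have $F\circ\Psi=G$.

The lines $\R u(s)$ and the lines $\R v(t)$ form two disjoint connected sets,
and each of $u,v$ stays in an open half-plane. Translation by
$\lambda\in\Lambda$ preserves the pair of asymptotic directions, so it must
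preserve each of the fields $\Psi_s$, $\Psi_t$. Hence it has the form
$(s,t)\mapsto(s+p_\lambda,t+q_\lambda)$, where $p_\lambda$ is a period of $u$
and $q_\lambda$ is a period of $v$ (possibly zero). It follows that
$\Phi_u(p_\lambda)\,G\,\Phi_v(q_\lambda)^{-1}=G$. The image of $G$ spans
$\R^4$, so $\Phi_u(p_\lambda)=\Phi_v(q_\lambda)=\pm1$.

The periods of $u$ at which $\Phi_u=\pm1$ form a discrete subgroup $p\Z$ of
$\R$; define $q\Z$ similarly for $v$. As $\Lambda$ has rank $2$, we may take
$p,q>0$. Let $U,V$ and $\eps,\eps'$ be the displacements and holonomies of
$u|_{[0,p]}$ and $v|_{[0,q]}$. The two sets of lines above are disjoint compact
arcs of the projective line, so they are separated by two lines $\R e,\R f$.
Thus $(U,V)$ is compatible, and
$\lambda=\Psi(p_\lambda,q_\lambda)\in\Lambda(U,V)$ for all $\lambda\in\Lambda$.
\end{proof}

\section{The Immersible Flat Tori}

Up to an isometry of $\E$, any lattice $\Lambda$ has a \emph{reduced basis}
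\begin{equation}\label{E:reduced}
 w=(a,0),\quad z=(b,h),\qquad 0\leq b\leq\tfrac a2,\quad h>0,\quad
 0<a\leq\abs z.
\end{equation}
This notation is fixed from now on. The torus $T=\E/\Lambda$ has systole $a$
and area $ah$, and it is rectangular if and only if $b=0$. The angle $\omega$
between $w$ and $z$ lies in $[\frac\pi3,\frac\pi2]$, and the other two angles
of the triangle $0,w,z$ are acute. The diameter of $T$ is the largest distance
from a point of $\E$ to $\Lambda$, and it equals the circumradius of this
triangle. The gaps $G_j$ ($j\geq3$ odd) were defined in \eqref{E:gap}. Our main
result is the following.

\begin{thmA}\label{T:A}
Let $T=\E/\Lambda$ be a flat torus.
\begin{enumerate}
\item[(a)] If $\diam T\leq\pi$, then $T$ is immersible if and only if it is
isometric to a Clifford torus.
\item[(b)] If $\diam T>\pi$ and $T$ lies in no gap, then $T$ is immersible.
\item[(c)] If $T\in G_j$ with $j\geq5$, or if $T\in G_3$ is rectangular, then
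$T$ is not immersible.
\item[(d)] If $T\in G_3$, then $T$ is immersible if and only if the condition
of Theorem~B below is met by two vectors $U,V$ of the finite set
$\{W\in\bigcup_{N=1}^{18}\frac1N\Lambda : \abs W<12\pi\}$.
\end{enumerate}
\end{thmA}

\begin{exms}
(a) We shall see in (\ref{L:gap}) that $a\leq2\pi/\sqrt3$ and $h>2\pi$ in any
gap. Hence only the diameter matters when $h\leq\sqrt3\,a$. The square torus of
side $a$ is immersible if and only if $a\geq\pi\sqrt2$. The hexagonal torus of
systole $a$ is immersible if and only if $a>\pi\sqrt3$.

(b) The rectangular torus with sides $a\leq h$ is immersible if $a\geq2\pi$. If
$a=2\pi\sin\phi<2\pi$, it is immersible if and only if $h\geq2\pi\cos\phi$ and
\[
 \cos\phi\,\sin\Big(\frac h{2j\cos\phi}\Big)<\cos\frac\pi{2j}
 \qquad\text{for every odd $j\geq3$ with }j>\frac h{2\pi\cos\phi}.
\]
In particular, $G_j$ contains a rectangular torus of systole $2\pi\sin\phi$
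precisely when $2\phi\leq\frac\pi j$. By thm.~D of \cite{SZ}, this is also the
condition for circles traversed $j-1$ and $j+1$ times to lie in different
components when $\rho_1-\rho_2=2\phi$.

(c) Every flat torus of area at least $4\pi^2$ is immersible, and this constant
cannot be replaced by any number smaller than $\pi^3$; see (\ref{C:area}).
\end{exms}

\subsection*{The holes of a sector}
Let $S=S(e,f)$ have angle $\rho$. For $0<x,y<\pi$, let
$\ell(x,y)=\norm{\exp(xe)\exp(yf)}$. Then $0<\ell(x,y)<\pi$ and
\begin{equation}\label{E:ell}
 \cos\ell(x,y)=\cos x\cos y-\cos\rho\,\sin x\sin y.
\end{equation}

\begin{defn}
For $W=xe+yf\in S$, set
\[
 \delta(W)=\begin{cases}
 \pi-\ell(x,y)&\text{if $x<\pi$ and $y<\pi$,}\\
 \min\{\abs{W-\pi e},\abs{W-\pi f}\}&\text{otherwise.}
 \end{cases}
\]
The \emph{holes} of $S$ are the sets $K_0(S)=\{W\in S:\abs W<\pi\}$ and
\[
 K_j(S)=\big\{W\in S : \delta(W/j)\leq\pi/j\big\}\qquad(j\geq1).
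\]
\end{defn}

Note that $\abs{W-\pi e}\leq\abs{W-\pi f}$ when $x\geq y$. Theorem A will be
derived from the following two results.

\begin{thmB}\label{T:B}
The torus $\E/\Lambda$ is immersible if and only if there exist independent
unit vectors $e,f$, signs $\eps,\eps'$ and vectors
\[
 U\in S(e,f)\smallsetminus\bigcup_{(-1)^j=-\eps}K_j\big(S(e,f)\big),\qquad
 V\in S(e,-f)\smallsetminus\bigcup_{(-1)^j=-\eps'}K_j\big(S(e,-f)\big)
\]
such that $\Lambda\subset\{mU+nV : m,n\in\Z,\ \eps^m\eps'^n=1\}$.
\end{thmB}

\begin{thmC}\label{T:C}
For every sector $S$,
\[
 R_{+1}(S)=S\smallsetminus\bigcup_{j\ \mathrm{odd}}K_j(S)\qquad\text{and}\qquad
 R_{-1}(S)=S\smallsetminus\bigcup_{j\ \mathrm{even}}K_j(S).
\]
\end{thmC}

In view of \eqref{E:curve}, Theorem C is a complete system of isoperimetric and
reverse isoperimetric inequalities for closed curves on $\Ss^2$, simple or not,
with geodesic curvature in a given open interval other than $\R$.

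\section{Grafting}

In this section we show that closed curves avoid the holes. We first estimate
the holonomy of an arc in terms of its displacement.

\subsection*{Two comparison lemmas}
For closed curves, the inequality in the next lemma is Weiner's \cite{Wei2}.

\begin{lemma}\label{L:half}
Let $e\in\E$ be a unit vector and let $u$ be a control in one of the open
half-planes bounded by $\R e$. Then
\[
 \norm{(-1)^jH(u)}\leq\abs{\Delta(u)-j\pi e}\qquad\text{for every $j\in\Z$}.
\]
Equality can hold only if $j=0$ and $u$ has constant direction.
\end{lemma}

\begin{proof}
Let $e^\perp$ be the unit normal pointing into the half-plane. After a
reparametrization, $u=p(t)e+Ye^\perp$ on $[0,1]$, with $Y>0$ constant. Put
\[
 X=\int_0^1p-j\pi,\qquad\psi(t)=\int_0^tp-tX,\qquad g=\Phi_u\exp(-\psi e).
\]
Then $\psi(0)=0$ and $\psi(1)=j\pi$, so $g$ joins $1$ to $(-1)^jH(u)$. Also,
\[
 g^{-1}\dot g=Xe+Y\exp(\psi e)\,e^\perp\exp(-\psi e),
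\]
and the two terms are orthogonal. Hence $g$ has constant speed
$\sqrt{X^2+Y^2}=\abs{\Delta(u)-j\pi e}$, which proves the inequality. If
equality holds, then $g$ is a geodesic and $g^{-1}\dot g$ is constant. This
forces $\psi\equiv0$, so that $j=0$ and $p$ is constant.
\end{proof}

Let $S=S(e,f)$ for the rest of the section. For $0<x,y<\pi$ we have
\begin{equation}\label{E:chain}
 \ell(x,y)<\abs{xe+yf}<x+y\leq2\pi-\ell(x,y).
\end{equation}
The first inequality is (\ref{L:half}) for $[xe]*[yf]$, with $j=0$ and any open
half-plane containing $e$ and $f$. The last one holds because $\ell(x,y)$ is
the distance between $\exp(-xe)$ and $\exp(yf)$, which lie at distances $\pi-x$
and $\pi-y$ from $-1$. It follows that $\delta(W)>\big|\abs W-\pi\big|$ for all
$W\in S$, and so
\begin{equation}\label{E:annulus}
 (j-1)\pi<\abs W<(j+1)\pi\qquad\text{for all }W\in K_j(S).
\end{equation}

\begin{lemma}\label{L:corner}
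Let $u$ be a control in $S$ with $\Delta(u)=xe+yf$, where $x,y<\pi$. Then
$\norm{H(u)}>\ell(x,y)$.
\end{lemma}

\begin{proof}
For $N\geq1$ and $(x,y)\in[0,\pi]^2$, let $\mu_N(x,y)$ be the maximum of
\[
 \re\big(\exp(x_1e)\exp(y_1f)\cdots\exp(x_Ne)\exp(y_Nf)\big)
\]
over all $x_i,y_i\geq0$ with $\sum x_i=x$ and $\sum y_i=y$. The function
$\mu_N$ is continuous, and $\mu_N\geq\cos\ell>-1$ on the open square. We claim
that at each point of the open square, $\mu_N$ equals either $1$ or $\cos\ell$.

Suppose that $\mu_N(x,y)<1$ and take a maximizing product. We may delete
trivial factors, merge neighboring ones and permute cyclically, so we may
assume that it has $2n$ alternating factors, with all $x_i,y_i\in(0,\pi)$. Let
$m_r$ ($r$ mod $2n$) be the imaginary part of the product obtained by moving
the first $r$ factors to the end. The $m_r$ have a common norm, which is not
zero. The vector $m_{2i-1}$ is obtained by rotating $m_{2i-2}$ about $e$
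through the angle $-2x_i$, and $m_{2i}$ by rotating $m_{2i-1}$ about $f$
through $-2y_i$. None of these rotations is trivial. The partial derivatives of
the real part of the product with respect to $x_i$ and $y_i$ are
\[
 -\gen{e,m_{2i-2}}=-\gen{e,m_{2i-1}}\qquad\text{and}\qquad
 -\gen{f,m_{2i-1}}=-\gen{f,m_{2i}}.
\]
By the Lagrange multiplier rule, all the $m_r$ have the same projection onto
$\E$. Hence they take at most two values, which are mirror images in $\E$.

If $m_r=m_{r+1}$ for some $r$, then this vector is parallel to $e$ or to $f$,
so it lies in $\E$. All the $m_r$ are then equal, hence parallel to both $e$
and $f$, which is absurd. Thus the two values alternate. There is only one
rotation about a given axis which takes one of them to the other, so $x_i=x/n$
and $y_i=y/n$ for all $i$. Consequently
$\mu_N(x,y)=\cos\big(n\ell(\frac xn,\frac yn)\big)$. By the last inequality in
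\eqref{E:norm} and by \eqref{E:chain},
\[
 \ell(x,y)\leq n\,\ell\big(\tfrac xn,\tfrac yn\big)\leq x+y\leq2\pi-\ell(x,y).
\]
Therefore $\mu_N(x,y)\leq\cos\ell(x,y)$, and the claim follows.

The open square is connected, $\cos\ell<1$ on it, and $\mu_N<1$ near
$(\frac\pi2,0)$. Hence $\mu_N=\cos\ell$ on the whole open square. Now divide
the domain of $u$ into $N$ equal intervals, and replace $u$ on each of them by
the control $[x_ie]*[y_if]$ with the same displacement. This changes $H(u)$ by
$O(1/N)$. Letting $N\to\infty$ we obtain $\norm{H(u)}\geq\ell(x,y)$.

If $u$ has constant direction, the inequality is strict by \eqref{E:chain}.
Otherwise, (\ref{L:submersion}) allows us to decrease $\norm{H(u)}$ by a small
perturbation of $u$ which preserves $\Delta(u)$, so equality is again
impossible.
\end{proof}

\subsection*{Undoing grafts}
If a control $v$ is grafted into $u=u'*u''$, the displacement increases by
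$\Delta(v)$, and
\[
 H(u'*v*u'')=\big(H(u')H(v)H(u')^{-1}\big)\,H(u).
\]
This is the identity which underlies \S3 of \cite{SZ}. The point where the
graft is made affects only the conjugating factor, which $\norm{\ }$ does not
see. We now show that, up to cyclic shifts, any control in $S$ is obtained by
successively grafting $j$ pieces of equal displacement. The pieces are found by
the argument of the universal chord theorem (cf.~\cite{Hop}).

\begin{lemma}\label{L:ungraft}
Let $u$ be a control in $S$ and $j\geq1$. Then there are controls
$u_1,\dots,u_j$ in $S$, each with displacement $\Delta(u)/j$, such that $H(u)$
is a product of conjugates of $H(u_1),\dots,H(u_j)$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=1$ being trivial. Take a linear form $\xi$
on $\E$ which is positive on $e$ and $f$. Reparametrize $u$ over $[0,1]$ so
that $\xi(u)$ is constant, and extend it periodically. The function
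\[
 t\mapsto\int_t^{t+1/j}u-\frac1j\,\Delta(u)
\]
is continuous, takes values in the line $\ker\xi$, and has mean zero. Hence it
vanishes at some $t$. Let $u_1$ and $u'$ be the restrictions of $u$ to
$[t,t+\frac1j]$ and $[t+\frac1j,t+1]$. Then $H(u)$ is conjugate to
$H(u_1)H(u')$, and it remains to apply the inductive hypothesis to $u'$.
\end{proof}

\begin{prop}\label{P:necessary}
If $W\in R_\eps(S)$, $j\geq0$ and $(-1)^j=-\eps$, then $W\notin K_j(S)$.
\end{prop}

\begin{proof}
Let $u$ be a control in $S$ with $\Delta(u)=W$ and $H(u)=\eps$, so that
$\norm{(-1)^jH(u)}=\pi$. For $j=0$, (\ref{L:half}) gives $\abs W\geq\pi$. For
$j\geq1$, write $W/j=xe+yf$. The same lemma gives $\abs{W-j\pi e}>\pi$ and
$\abs{W-j\pi f}>\pi$, which proves the assertion unless $x,y<\pi$. In that
case, (\ref{L:ungraft}), \eqref{E:norm} and (\ref{L:corner}) yield
\[
 \pi=\norm{(-1)^jH(u)}\leq\sum_{i=1}^j\norm{-H(u_i)}
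 <j\big(\pi-\ell(x,y)\big)=j\,\delta(W/j).\qedhere
\]
\end{proof}

\section{Bending of Circles}

We now construct closed curves with any displacement outside the holes. They
consist of arcs of circles, that is, their controls are piecewise constant. By
(\ref{L:smooth}) such curves can be smoothed, and we use this without further
comment. As before, $S=S(e,f)$.

\begin{lemma}\label{L:two}
Let $W\in S$ and $\abs W\leq2\pi$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $W\in R_{+1}(S)$.
\item[(ii)] $\abs{W-\pi e}>\pi$ and $\abs{W-\pi f}>\pi$.
\item[(iii)] The angle between $W$ and each edge of $S$ exceeds
$\arccos(\abs W/2\pi)$.
\item[(iv)] $W=\pi v+\pi v'$ for some unit vectors $v,v'\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{L:half}), (i) implies (ii). The law of cosines shows that (ii) and
(iii) are equivalent. If (iii) holds, let $v,v'$ be the unit vectors at angles
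$\pm\arccos(\abs W/2\pi)$ from $W$; this gives (iv). Finally,
$[\pi v]*[\pi v']$ has holonomy $(-1)^2=1$, so (iv) implies (i).
\end{proof}

\begin{prop}\label{P:sufficient}
Suppose that $W\in S$ lies in no hole $K_j(S)$ with $(-1)^j=-\eps$. Then
$W\in R_\eps(S)$.
\end{prop}

\begin{proof}
If $\abs W=k\pi$ with $(-1)^k=\eps$, we use the control $[W]$, which is a
circle traversed $k$ times. Otherwise $\big|\abs W-j\pi\big|<\pi$ for some
$j\geq0$ with $(-1)^j=-\eps$. Since $W\notin K_j(S)$, we have $j\geq1$. If
$j=1$, then $\delta(W)>\pi$, so condition (ii) of (\ref{L:two}) holds and we
are done.

Let $j\geq2$ and $W_0=W/j=xe+yf$, so that $\delta(W_0)>\frac\pi j$ and
$\abs{W_0}<2\pi$. We may assume that $x\geq y$. Define a control $u_1$ in the
closure of $S$, with domain $[0,1]$ and displacement $W_0$, as follows.
\begin{enumerate}
\item[(a)] If $x<\pi$, let $u_1=[xe]*[yf]$. Then $\norm{-H(u_1)}=\delta(W_0)$.
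\item[(b)] If $x\geq\pi$ and $\delta(W_0)\leq\pi$, let
$u_1=[\pi e]*[W_0-\pi e]$. Again $\norm{-H(u_1)}=\delta(W_0)$.
\item[(c)] If $x\geq\pi$ and $\delta(W_0)>\pi$, let $u_1=[\pi v]*[\pi v']$,
with $v,v'$ given by (\ref{L:two}). Then $\norm{-H(u_1)}=\pi$.
\end{enumerate}
In all cases $\norm{-H(u_1)}>\frac\pi j$. On the other hand, the constant
control $u_0\equiv W_0$ satisfies
$\norm{-H(u_0)}=\big|\abs{W_0}-\pi\big|<\frac\pi j$. Hence there is $s\in(0,1)$
such that $u_s=(1-s)u_0+su_1$ satisfies $\norm{-H(u_s)}=\frac\pi j$. This is a
control in $S$ with displacement $W_0$, and $(-H(u_s))^j=-1$. The concatenation
of $j$ copies of $u_s$ has displacement $W$ and holonomy $(-1)^{j+1}=\eps$.
\end{proof}

\begin{urem}
The resulting curve consists of $2j$ arcs of circles of two alternating radii,
like those in the bending of the $(j-1)$-equator (\cite{SZ}, \S6).
Propositions (\ref{P:necessary}) and (\ref{P:sufficient}) together prove
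Theorem C, which we use freely from now on.
\end{urem}

\section{Tori outside the Gaps}

\subsection*{Tori of small diameter}
We first apply (\ref{L:half}) to concatenations of the two curves of a
compatible pair.

\begin{lemma}\label{L:discs}
Let $(U,V)$ be a compatible pair with sectors $S(e,\pm f)$, let $j\in\Z$, and
let $W=mU+nV\neq0$ have sign $(-1)^{j+1}$. Then
\[
 \abs{W-j\pi e}\geq\pi\ \text{ if }mn\leq0,\qquad
 \abs{W-j\pi f}\geq\pi\ \text{ if }mn\geq0.
\]
Equality can hold only if $j=0$ and $mn=0$.
\end{lemma}

\begin{proof}
Concatenate $m$ copies of the control of $U$ and $n$ copies of that of $V$,
using the reverse for negative multiples. The result has displacement $W$ and
holonomy $(-1)^{j+1}$. It lies in an open half-plane bounded by $\R e$ if
$mn\leq0$, and in one bounded by $\R f$ if $mn\geq0$. Its direction is not
constant if $mn\neq0$. Now use (\ref{L:half}).
\end{proof}

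The inequality in the next result is also a consequence of \cite{EKU}.

\begin{prop}\label{P:small}
If $T$ is immersible, then $\diam T\geq\pi$, and equality holds only if $T$ is
isometric to a Clifford torus.
\end{prop}

\begin{proof}
Let $\Lambda\subset\Lambda(U,V)$ as in (\ref{P:kitagawa}). Suppose first that
$\eps=\eps'=1$. We may assume that $\gen{U,V}\geq0$. Let $e$ be the common edge
and $Q(W)=\abs{W-\pi e}^2-\pi^2$. By (\ref{L:discs}), $Q(mU+nV)>0$ if $mn\leq0$
and $(m,n)\neq(0,0)$. If $mn>0$, then
\[
 Q(mU+nV)=Q(mU)+Q(nV)+2mn\gen{U,V}>0
\]
as well. So $\pi e$ is at distance $\pi$ from $0$ and farther from every other
point of $\Lambda$. Moving it slightly away from $0$ shows that $\diam T>\pi$.

Suppose now that one of the signs, say $\eps$, is $-1$. Every vector in
$U+\Lambda$ has sign $-1$, hence norm at least $\pi$ by (\ref{L:discs}). Thus
$\diam T\geq\pi$. If equality holds, at least three vectors of $U+\Lambda$ have
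norm $\pi$; otherwise a small motion of the origin would increase its distance
from $U+\Lambda$. By (\ref{L:discs}), each of them is a multiple of $U$ or of
$V$. That generator has sign $-1$, hence norm at least $\pi$, so the three
vectors are among $\pm U,\pm V$. Therefore $\abs U=\abs V=\pi$ and
$\eps=\eps'=-1$. The differences of the three vectors lie in $\Lambda$ and
generate $\Lambda(U,V)$. Hence $\Lambda$ has the orthogonal basis $U+V$, $U-V$,
and $\abs{U+V}^2+\abs{U-V}^2=4\pi^2$.
\end{proof}

\subsection*{Tori of large diameter}
For $0<\psi<\frac\pi2$, let $S_\psi$ be the sector with edges
$e=(\sin\psi,\cos\psi)$ and $f=(-\sin\psi,\cos\psi)$. If
$(b',h)=j(xe+yf)$, then
\begin{equation}\label{E:xy}
 x+y=\frac h{j\cos\psi},\qquad x-y=\frac{b'}{j\sin\psi}.
\end{equation}
For this sector, \eqref{E:ell} becomes
\begin{equation}\label{E:ellpsi}
 \cos\ell(x,y)=\cos^2\psi\,\cos(x+y)+\sin^2\psi\,\cos(x-y).
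\end{equation}

\begin{prop}\label{P:large}
If $\diam T>\pi$ and $T$ lies in no gap, then the reduced basis $(w,z)$, with
both signs equal to $+1$, is a compatible pair.
\end{prop}

\begin{proof}
There are three cases.

(a) $\abs z\leq2\pi$. Let $e$ point towards the circumcenter of the triangle
$0,w,z$. It divides $\omega$ into the angles $\alpha=\arccos(\abs w/2D)$ and
$\alpha'=\arccos(\abs z/2D)$, where $D=\diam T>\pi$. Let $f$ be the reflection
of $e$ in $\R w$. Then $w\in S(e,f)$ makes the angle $\alpha$ with both edges,
and $z\in S(e,-f)$ makes the angles $\alpha'$ and
$\pi-2\alpha-\alpha'\geq\alpha'$ with the edges. Now apply (\ref{L:two}).

(b) $\abs z>2\pi$ and $a\geq2\pi$. Let $e$ bisect $\omega$ and let $f\perp e$
be such that $w\in S(e,f)$. The distances from $w$ and $z$ to the lines $\R e$,
$\R f$ are at least $a\sin\frac\omega2$. This exceeds $\pi$, because
$\omega=\frac\pi3$ only when $a=\abs z$. But in a sector of angle $\frac\pi2$,
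every point of a hole $K_j$ with $j$ odd is within distance $\pi$ of one of
these lines. Indeed, this is clear if $j=1$ or if the second formula for
$\delta$ applies, and otherwise $\cos x\cos y\leq-\cos\frac\pi j$ forces
$\min\{x,y\}\leq\frac\pi j$. The assertion follows from Theorem C.

(c) $\abs z>2\pi$ and $a=2\pi\sin\phi<2\pi$. Since $b<\pi$, we have $h>\pi$.
Also $b/\sin\phi=2\pi b/a\leq\pi$, so $z\in S_\phi$ by \eqref{E:xy}. By
\eqref{E:annulus}, $z\notin K_1(S_\phi)$. Let $j\geq3$ be odd and write
$z=j(xe+yf)$ in terms of the edges of $S_\phi$; then $0\leq x-y\leq\frac\pi j$.
If $x<\pi$, then $z\in K_j(S_\phi)$ would imply $T\in G_j$, by \eqref{E:xy} and
\eqref{E:ellpsi}. If $x\geq\pi$, then $y\pm(x-\pi)\geq\pi-\frac\pi j$, and
\[
 \delta(z/j)^2=(y+x-\pi)^2\cos^2\phi+(y-x+\pi)^2\sin^2\phi>(\pi/j)^2.
\]
Hence $z\in R_{+1}(S_\phi)$ by Theorem C. By (\ref{R:basic}),
$z\in R_{+1}(S_\psi)$ for some $\psi<\phi$. The vector $w$ lies in a sector
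adjacent to $S_\psi$, and makes the angle $\frac\pi2-\psi>\arccos(a/2\pi)$ with
both of its edges. We conclude by (\ref{L:two}).
\end{proof}

\section{Tori in a Gap}

Throughout this section $T\in G_j$ for some odd $j\geq3$, and $a=2\pi\sin\phi$.
We abbreviate
\[
 \theta=\frac h{j\cos\phi},\quad \theta_j=\pi-\frac\pi j,\quad
 c=\cos\frac{2\pi b}{ja},\quad c_j=\cos\frac\pi j,\quad
 \tau=\frac{\sin^2\phi}{\cos\phi},\quad
 \beta=\frac{c+c_j}{\theta_j\sin\theta_j}-\frac12.
\]
Note that $c\geq c_j\geq\frac12$ and $1-\cos\phi\leq\frac\tau2$, and that
$t\mapsto t\sin t$ is decreasing on $[\frac{2\pi}3,\frac{4\pi}3]$.

\begin{lemma}\label{L:gap}
With this notation:
\begin{enumerate}
\item[(a)] $\sin\phi\leq\tan\frac\pi{2j}$; in particular, $a\leq2\pi/\sqrt3$.
If $b=0$, then $a\leq\pi$.
\item[(b)] $(j-1)\pi(1+\beta\tau)\leq h<(j+1)\pi\cos\phi$.
\item[(c)] $\beta>\frac1{20}$ always, $\beta>\frac8{27}$ if $b=0$, and
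$\beta>\frac12$ if $j\geq5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inequality \eqref{E:gap} can be rewritten as
\begin{equation}\label{E:gap2}
 \cos\theta\leq-c_j-(c+c_j)\tan^2\phi.
\end{equation}
Since $\cos\theta\geq-1$, we get $\sin^2\phi\leq(1-c_j)/(1+c)$, which gives
(a). Since $0<\theta<2\pi$, we also get $\abs{\theta-\pi}<\frac\pi j$, which
gives the upper bound in (b). The cosine is convex on this interval, so
$\cos\theta\geq-c_j-(\theta-\theta_j)\sin\theta_j$. Together with
\eqref{E:gap2}, this yields
$\theta\geq\theta_j\big(1+(\beta+\frac12)\tan^2\phi\big)$. Multiplying by
$j\cos\phi$,
\[
 h\geq(j-1)\pi\big(\cos\phi+(\beta+\tfrac12)\tau\big)
 \geq(j-1)\pi(1+\beta\tau).
\]
For $j=3$ we have $\theta_j\sin\theta_j=\pi/\sqrt3$. Hence
$\beta\geq\frac{\sqrt3}\pi-\frac12>0.051$, and
$\beta=\frac{3\sqrt3}{2\pi}-\frac12>0.32$ if $b=0$. For $j\geq5$ we have
$c+c_j\geq2\cos\frac\pi5>1.6$ and
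$\theta_j\sin\theta_j\leq\frac{4\pi}5\sin\frac\pi5<1.5$. This proves (c).
\end{proof}

Assume for the rest of the section that $T$ is immersible, and let
$\Lambda\subset\Lambda(U,V)$ as in (\ref{P:kitagawa}). After exchanging $U,V$
and changing their directions, we may write
\[
 w=mU-nV,\qquad m>0,\quad n\geq0.
\]
We shall bound $\beta$ from above, treating $n=0$ and $n>0$ separately.

\subsection*{The case $n=0$}
Here a shortest closed geodesic of $T$ is homotopic to an asymptotic curve.

\begin{lemma}\label{L:caseA}
If $n=0$, then $\beta<\frac1{10}$, and $\Lambda\subset\Lambda(U',V')$ for a
compatible pair of vectors $U',V'\in\frac12\Lambda$ of norm less than $4\pi$.
\end{lemma}

\begin{proof}
If $U$ had sign $-1$, then $m$ would be even and $a=m\abs U\geq2\pi$. So
$U=w/m$ has sign $+1$. Let $\psi\in(0,\phi]$ satisfy $m\sin\psi=\sin\phi$. By
(\ref{L:two}), both edges of the sector of $U$ make an angle greater than
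$\frac\pi2-\psi$ with $w$. Hence the sector of $V$ is contained in $S_\psi$ or
in $-S_\psi$. Write $z=m'U+n'V$. The vector $z'=n'V$ has sign $+1$ and is of
the form $(b',h)$, so $z'\in R_{+1}(S_\psi)$ by (\ref{R:basic}). Therefore
$z'\notin K_j(S_\psi)$.

Write $z'=j(xe+yf)$ in terms of the edges of $S_\psi$, and let $\theta'=x+y$.
By \eqref{E:xy} and (\ref{L:gap}),
$\theta_j<\theta'\leq\theta<\pi+\frac\pi j$. If $x\geq\pi$ or $y\geq\pi$, the
triangle inequality would give $\delta(z'/j)\leq\theta'-\pi<\frac\pi j$. Thus
$x,y<\pi$, and by \eqref{E:ellpsi},
\begin{equation}\label{E:outside}
 \cos^2\psi\,\cos\theta'+\sin^2\psi\,\cos(x-y)>-c_j.
\end{equation}
If $m=1$, then $\psi=\phi$, $\theta'=\theta$ and $\abs{b'}=\abs{b-m'a}\geq b$.
Hence $\cos(x-y)\leq c$, and \eqref{E:outside} contradicts \eqref{E:gap}.

So $m\geq2$. From \eqref{E:outside} we obtain
$\cos\theta'>-c_j-(1+c_j)\tan^2\psi$. Using \eqref{E:gap2} and
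$m\tan\psi\leq\tan\phi$,
\[
 \cos\theta'-\cos\theta>\Big(c+c_j-\frac{1+c_j}{m^2}\Big)\tan^2\phi.
\]
On the other hand,
$(\theta/\theta')^2=\cos^2\psi/\cos^2\phi=1+(1-m^{-2})\tan^2\phi$, so that
\[
 \cos\theta'-\cos\theta\leq\Big(\frac\theta{\theta'}-1\Big)\theta'\sin\theta'
 \leq\tfrac12(1-m^{-2})\,\theta_j\sin\theta_j\,\tan^2\phi.
\]
Comparing the two estimates, and using $1+c_j\leq\frac32(c+c_j)$, we find that
\[
 m^2\beta<\frac{1+c_j}{\theta_j\sin\theta_j}-\frac12\leq\frac32\beta+\frac14.
\]
Hence $\beta<\frac1{10}$. By (\ref{L:gap}\,(c)) it follows that $j=3$ and
$m=2$. The pair $U'=w/2$, $V'=z'$ has the required properties, since
$\abs{z'}\leq h/\cos\psi<4\pi$.
\end{proof}

\subsection*{The case $n>0$}
Let $e$ be the common edge of $(U,V)$. Choose integers $k,k'$ with
$(-1)^k=\eps$ and $(-1)^{k'}=\eps'$ such that
\[
 \eta=\gen{U,e}-k\pi\qquad\text{and}\qquad\eta'=\gen{V,e}-k'\pi
\]
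lie in $[-\pi,\pi]$. The vectors $U$ and $V$ lie on opposite sides of $\R e$;
let $r,r'>0$ be their distances from this line. Applying (\ref{L:discs}) with
$k\pm1$ in place of $j$, we get $(\pi-\abs\eta)^2+r^2\geq\pi^2$, and similarly
for $V$. Therefore
\begin{equation}\label{E:eta}
 \abs\eta\leq r,\qquad\abs{\eta'}\leq r'.
\end{equation}
The component of $w$ normal to $e$ has norm $mr+nr'$. Hence
\[
 \pi\abs{mk-nk'}\leq\abs{\gen{w,e}}+mr+nr'\leq\sqrt2\,a<2\pi.
\]
Since $w$ has sign $+1$, the integer $mk-nk'$ is even, so it vanishes. Set
\[
 M=mk=nk',\qquad A=mU-M\pi e,\qquad B=nV-M\pi e.
\]
Then $A-B=w$, and the segment $AB$ crosses $\R e$ at an interior point $pe$.
Let $\chi\in[0,\frac\pi2)$ be the angle between $\R e$ and the normal to $w$.

\begin{lemma}\label{L:caseB}
If $n>0$, then $M\geq1$ and
\begin{equation}\label{E:p}
 M\pi\beta\tau\leq p\leq\pi(1-\cos\phi).
\end{equation}
Consequently $M\beta\leq\frac12$. Moreover, $U$ and $V$ have norm less than
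$12\pi$ and lie in $\frac1N\Lambda$ for some $N\leq18$.
\end{lemma}

\begin{proof}
By \eqref{E:eta},
\[
 \abs p=\frac{\abs{nr'\cdot m\eta+mr\cdot n\eta'}}{mr+nr'}
 \leq\frac{2\,mr\cdot nr'}{mr+nr'}\leq\frac a2<\pi.
\]
So $pe$ lies in one of the two closed discs of radius $\pi$ centered at
$\pm\pi e$. By (\ref{L:discs}), neither $A$ nor $B$ is an interior point of
these discs. The chord which the line $AB$ cuts from the disc containing $pe$
is thus contained in the segment $AB$, and has length at most $2\pi\sin\phi$.
In terms of the distance from the center to the line, this says that
\begin{equation}\label{E:chord}
 (\pi-\abs p)\cos\chi\geq\pi\cos\phi.
\end{equation}
In particular, $\abs p\leq\pi(1-\cos\phi)$.

The segment from $mU$ to $nV$ crosses $\R e$ at a positive multiple of $e$, so
$M\pi+p>0$ and $M\geq0$. Suppose that $M=0$. Then $k=k'=0$ and both signs are
$+1$. By \eqref{E:eta}, $\gen{A,B}\leq0$, hence
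$\abs U,\abs V\leq a<\pi\sqrt2$. By (\ref{L:two}), both sectors have angle
greater than $\frac\pi2$. This is impossible, as the angles add up to $\pi$.
Thus $M\geq1$.

Let $\xi$ be the linear form on $\E$ with $\xi(U)=k$ and $\xi(V)=k'$. It takes
even values on $\Lambda$, and it vanishes on $w$, so it is a nonzero multiple
of the second coordinate. Write $\abs{\xi(z)}=2\nu$, where $\nu\geq1$ is an
integer. The second coordinate of $mU$ is $\pm(M\pi+p)\cos\chi$, and
$\xi(mU)=M$. Therefore
\[
 h=2\nu\Big(\pi+\frac pM\Big)\cos\chi.
\]
By \eqref{E:chord}, $h\geq2\nu\pi\cos\phi$, so the upper bound in
(\ref{L:gap}\,(b)) gives $2\nu\leq j-1$. The lower bound then gives
$p\geq M\pi\beta\tau$. This proves \eqref{E:p}, and $M\beta\leq\frac12$ follows
from $1-\cos\phi\leq\frac\tau2$.

By (\ref{L:gap}\,(c)) we now have $M\leq9$ and $j=3$, hence $\nu=1$. Both $mU$
and $nV$ have norm at most $M\pi+p+a<12\pi$. The parallelogram spanned by $mU$
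and $nV$ has area $aMh/2$. Hence the index of $\Lambda$ in $\Z U+\Z V$ is
$N=2mn/M\leq2M\leq18$, and $NU,NV\in\Lambda$.
\end{proof}

For rectangular tori we need a better estimate when $M=1$. It comes from the
hole $K_2$.

\begin{lemma}\label{L:convex}
If $n>0$, $M=1$ and $a\leq\pi$, then $\beta\leq\frac8{27}$.
\end{lemma}

\begin{proof}
Here $m=n=k=k'=1$, and both signs are $-1$. One of the two sectors, say that of
$V$, has angle at most $\frac\pi2$. It is contained in a sector $S'$ of angle
$\frac\pi2$ with edge $e$, so $V\notin K_2(S')$. The coordinates of $V/2$ in
$S'$ are $x=\frac12(\pi+\eta')$ and $y=\frac12r'$, where
$\abs{\eta'}\leq r'<a\leq\pi$. Hence $\cos x\cos y>0$, that is, $\eta'<0$.

Thus $\gen{B,e}<0<p$. It follows that $\chi>0$, and that the $e$-coordinate
increases at the rate $\sin\chi$ along the segment from $B$ to $A$. Put
$t=(\pi-p)\sin\chi$ and $P=p(\pi-p)$. Then
\[
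 \abs{B-pe}\geq\frac p{\sin\chi}=\frac Pt.
\]
The ray from $pe$ through $A$ leaves the disc of radius $\pi$ centered at
$\pi e$ after a distance $t+\sqrt{t^2+p(2\pi-p)}$. By the Cauchy--Schwarz
inequality,
\[
 \abs{A-pe}\geq t+\sqrt{t^2+2P}\geq\tfrac32t+\sqrt{3P/2}.
\]
Adding these estimates gives $a\geq3\sqrt{3P/2}$. By \eqref{E:p},
$P\geq\pi^2\beta\tau\cos\phi=\beta a^2/4$. Hence $\beta\leq\frac8{27}$.
\end{proof}

\section{Proof of the Main Theorems}

The theorems of \S2 now follow by combining the preceding sections.

\begin{proof}[Proof of Theorem C]
The two inclusions are (\ref{P:necessary}) and (\ref{P:sufficient}).
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem C, the stated conditions on $U$ and $V$ say that they form a
compatible pair. Now apply (\ref{P:kitagawa}).
\end{proof}

\begin{proof}[Proof of Theorem A]
Part (a) is (\ref{P:small}). Part (b) follows from (\ref{P:large}) and
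(\ref{P:kitagawa}).

Let $T\in G_j$ be immersible. By (\ref{L:caseA}) and (\ref{L:caseB}),
$\beta\leq\frac12$, so $j=3$ by (\ref{L:gap}\,(c)). Suppose also that $b=0$, so
that $a\leq\pi$ and $\beta>\frac8{27}$. If $n=0$, this contradicts
(\ref{L:caseA}). If $n>0$, it contradicts (\ref{L:caseB}) when $M\geq2$, and
(\ref{L:convex}) when $M=1$. This proves (c). Part (d) follows from Theorem B
and the last assertions of (\ref{L:caseA}) and (\ref{L:caseB}).
\end{proof}

\begin{cor}\label{C:area}
Every flat torus of area at least $4\pi^2$ is immersible. There are flat tori
which are not immersible and whose areas are arbitrarily close to $\pi^3$.
\end{cor}

\begin{proof}
If $\diam T\leq\pi$, the triangle $0,w,z$ has circumradius at most $\pi$, so
$T$ has area at most $\frac{3\sqrt3}2\pi^2<4\pi^2$. If $T\in G_j$, then
$ah<\pi^2(j+1)\sin2\phi$ by (\ref{L:gap}). The factor $(j+1)\sin2\phi$ is at
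most $4$ for $j=3$. For $j\geq5$ it is at most
$2(j+1)\tan\frac\pi{2j}\leq12\tan\frac\pi{10}<4$. The first assertion now
follows from Theorem A\,(b). For the second, take $\phi=\frac\pi{2j}$, $b=0$
and $h=j\pi\cos\phi$. This torus lies in $G_j$ and has area
$j\pi^2\sin\frac\pi j$.
\end{proof}

\begin{urem}
Part (c) of Theorem A does not extend to all of $G_3$. Let $b=\frac a2$ and
$h=2\pi+\frac{a^2}{64}$, with $a$ small. For $j=3$, the left side of
\eqref{E:gap} is
\[
 -\frac12+\Big(1-\frac{\sqrt3}6\Big(\pi+\frac{\pi^2}{16}\Big)\Big)\sin^2\phi
 +O(a^4)<-\frac12,
\]
so $T\in G_3$. The vectors $z$ and $z-w$ lie in the two upper quadrants of
$\E$. By \eqref{E:annulus}, the only hole of odd index which could contain them
is $K_3$, but
\[
 \cos\frac h3\cos\frac a6=-\frac12+\Big(\frac1{144}-\frac{\sqrt3}{384}\Big)a^2
 +O(a^4)>-\frac12.
\]
Hence $(z,z-w)$ is a compatible pair with signs $+1$, and $T$ is immersible.
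\end{urem}

\appendix
\section{Basic Results on Perturbations of Controls}

The pair $(\Delta,H)$ is the endpoint map of a ball rolling on a plane
(cf.~\cite{Jur}). The following two facts about it are standard; we include
their short proofs.

\begin{lemma}\label{L:submersion}
Let $u\colon[0,1]\to S$ be a control in a sector, with nonconstant direction.
Then the derivative at $0$ of
$\zeta\mapsto(\Delta(u+\zeta),H(u+\zeta))\in\E\times\Ss^3$, defined on smooth
$1$-periodic maps $\zeta\colon\R\to\E$, is surjective.
\end{lemma}

\begin{proof}
After right translation by $H(u)^{-1}$, the derivative is
$\zeta\mapsto\big(\int\zeta,\int\Phi_u\zeta\Phi_u^{-1}\big)$. Suppose that its
image is orthogonal to $(-\lambda,q)$, where $\lambda\in\E$ and $q$ is an
imaginary quaternion. Then $\Phi_u^{-1}q\Phi_u=\lambda+g(t)\bj$ for some real
function $g$. Differentiating,
\[
 \dot g\,\bj=2\,\lambda\times u+2g\,\bj\times u.
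\]
The component in $\E$ shows that $g\equiv0$. Hence $\lambda$ is parallel to
$u(t)$ for all $t$, so $\lambda=0$ and $q=0$.
\end{proof}

\begin{lemma}\label{L:smooth}
If $u$ is a control in a sector $S$ and $H(u)=\eps=\pm1$, then
$\Delta(u)\in R_\eps(S)$.
\end{lemma}

\begin{proof}
If $u$ has constant direction, replace it by $[\Delta(u)]$. Otherwise,
parametrize it over $[0,1]$. By (\ref{L:submersion}), there is a small closed
ball $\mathcal B$ about $0$ in a $5$-dimensional space of smooth periodic maps
on which $\zeta\mapsto(\Delta,H)(u+\zeta)$ is an embedding into
$\E\times\Ss^3$. Let $u_i$ be periodic mollifications of $u$ which converge to
$u$ in $L^1$. Their values lie in a fixed compact convex subset of $S$, so we
may assume that $u_i+\zeta$ is a control in $S$ for all $i$ and all
$\zeta\in\mathcal B$. The maps $\zeta\mapsto(\Delta,H)(u_i+\zeta)$ converge
uniformly on $\mathcal B$ to the embedding above. By degree theory, they take
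the value $(\Delta(u),\eps)$ for large $i$.
\end{proof}

\end{document}
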